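\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1: #2.}}

\begin{document}

\title[A no-return theorem for Vlasov--Poisson]{A no-return theorem for the
Vlasov--Poisson system near homogeneous equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov--Poisson system on the torus of dimension $d\le3$, with
either sign of the interaction. We prove that a solution which is close to a
real analytic homogeneous equilibrium at two times, in a smooth norm, is close
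to it in $L^1$ at all intermediate times, however far apart the two times are.
No stability assumption is made. Thus a solution expelled by the two-stream or
the Jeans instability never returns in a smooth topology, and in such a
topology there are no homoclinic or heteroclinic orbits between these
equilibria. For $d=1$ we also exclude a return in the uniform norm with bounded
total variation. In every dimension, a nontrivial solution which emerges from
such an equilibrium and undergoes Landau damping ends with strictly larger
entropy. The two ingredients are (i) the KAM theorem, applied to the
distribution function regarded as a Hamiltonian, which shows that a return
makes most characteristics almost action minimizing, and (ii) an action
inequality at large velocities, which shows that the potential must then be
uniformly small.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ and $\iota\in\{1,-1\}$. We consider the system
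\begin{equation}\label{VP}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0,\qquad
(x,v)\in\T^d\times\R^d,\\
-\Delta\phi=\iota\Big(\rho-\int_{\T^d}\rho\,dx\Big),\qquad
\rho=\int_{\R^d}f\,dv,\qquad\int_{\T^d}\phi\,dx=0.
\end{gathered}
\end{equation}
It describes electrons in a neutralizing background if $\iota=1$, and
gravitating matter if $\iota=-1$. By a solution we mean a nonnegative $C^1$
function $f$ such that $(1+|v|)^m(f+|\nabla_{x,v}f|)$ is bounded on compact
time intervals for some $m>d+2$. The mass, the $L^p$ norms and the energy
\[
\frac12\iint|v|^2f\,dx\,dv+\frac\iota2\int|\nabla\phi|^2\,dx
\]
of a solution are conserved.

Every function $F(v)$ is a steady state, called a homogeneous equilibrium.
Under the stability condition of Penrose \cite{Pe}, small perturbations of
analytic or Gevrey regularity undergo Landau damping \cite{MV,BMM}. On the
other hand $F$ may have growing modes. The standard examples are a plasma made
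of two streams and a sufficiently cold gravitating Maxwellian. Arbitrarily
small smooth perturbations can then reach a fixed distance from $F$, see
\cite{GS,HH,HN}. These results follow the solution until the perturbation
ceases to be small, and say nothing about later times.

The first question about later times is whether the solution can come back.
The system is Hamiltonian and reversible, and its conservation laws do not
distinguish a solution which leaves $F$ from one which arrives there. For the
two-dimensional Euler equations, connecting orbits between unstable steady
states were conjectured in \cite{LL}. For \eqref{VP}, Mouhot and Villani
\cite[Section 14]{MV} exhibited homoclinic and heteroclinic trajectories near
stable equilibria, but the convergence at both ends is only weak. To our
knowledge it has been open, even for $d=1$, whether \eqref{VP} has a homoclinic
orbit to an unstable equilibrium in a strong topology. Growth of gradients has
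been derived from the twisting of the flow near stable steady states, where
the flow is under control for all times; see \cite{Ta}, and \cite{DEJ} for
ideal fluids. No such control is available after an instability.

For dispersive equations, a statement which forbids the return to an unstable
steady state is known as a one-pass theorem. Nakanishi and Schlag \cite{NS}
proved such theorems for ground states, using a virial identity and the
variational characterization. In this paper we prove a one-pass theorem for
\eqref{VP}. It needs no variational or spectral information on the equilibrium.

We call $F\in C^\infty(\R^d)$ \emph{admissible} if $F\ge0$,
$\int(1+|v|^2)F\,dv<\infty$, $F(v)\to0$ as $|v|\to\infty$, and
\begin{equation}\label{nondeg}
\det D^2F(v)\ne0\quad\text{for almost every }v\in\R^d.
\end{equation}
Then $F>0$ and $\nabla F\ne0$ almost everywhere. Condition \eqref{nondeg} is
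automatic if $F\not\equiv0$ is real analytic.\footnote{Choose a ball on whose
boundary $F<\frac12\max F$ and which contains a maximum point. For small $p$
the function $F(v)-p\cdot v$ has an interior maximum in this ball. Hence the
range of $\nabla F$ has interior points, and by Sard's theorem the analytic
function $\det D^2F$ is not identically zero.} In particular every finite sum
of Maxwellians is admissible. Our main result is the following.

\begin{theorem}\label{main}
Let $d\le3$, let $F_-$ and $F_+$ be admissible, and let $M,\delta>0$. There is
$\epsilon>0$ with the following property. If $T>0$ and $f$ is a solution on
$[0,T]$ such that
\begin{gather}
\|f(0)\|_{C^{2d+2}}+\|f(T)\|_{C^{2d+2}}+\iint(1+|v|^2)f(0)\,dx\,dv\le M,
\label{hyp1}\\
\|f(0)-F_-\|_{L^1}+\|f(T)-F_+\|_{L^1}<\epsilon,\label{hyp2}
\end{gather}
then
\begin{equation}\label{concl}
\sup_{0\le t\le T}\big(\|f(t)-F_-\|_{L^1}+\|\nabla\phi(t)\|_{L^2}\big)<\delta.
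\end{equation}
In particular, if $F_+\ne F_-$ and $\epsilon$ is small, no such solution
exists.
\end{theorem}

The point is that $\epsilon$ does not depend on $T$, and that derivatives of
$f$ are bounded only at the two end times. Once a solution has been expelled to
distance $\delta$, it can approach an admissible equilibrium again only with
large derivatives.

\begin{corollary}\label{cor}
Let $d\le3$ and let $F_\pm$ be admissible. Let $f\not\equiv F_-$ be a solution
on $\R$ which, as $t\to-\infty$, is bounded in $C^{2d+2}$ and converges to
$F_-$ in $L^1$. If $t_n\to+\infty$ and $f(t_n)\to F_+$ in $L^1$, then
$\|f(t_n)\|_{C^{2d+2}}\to\infty$. In particular there is no homoclinic or
heteroclinic orbit between admissible equilibria which is bounded in
$C^{2d+2}$.
\end{corollary}

In one dimension much less regularity suffices, and the second equilibrium may
be degenerate.

\begin{theorem}\label{oned}
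Let $d=1$, let $F_-$ be admissible, and let $F_+\in C^1(\R)$ tend to zero at
infinity. For all $M,\delta>0$ there is $\epsilon>0$ such that \eqref{concl}
holds for every $T>0$ and every solution on $[0,T]$ with
\begin{gather*}
\|\nabla_{x,v}f(T)\|_{L^1}+\iint(1+v^2)f(0)\,dx\,dv\le M,\\
\|f(0)-F_-\|_{C^1}+\|f(T)-F_+\|_{L^\infty}<\epsilon.
\end{gather*}
\end{theorem}

If the field decays, no uniform bound on derivatives of $f$ is needed. We
obtain a strict form of the increase of entropy in Landau damping, for
solutions of arbitrary size.

\begin{theorem}\label{entropy}
Let $d\ge1$ and let $F_-$ be admissible. Let $f\not\equiv F_-$ be a solution
on $\R$ such that $f(t)\to F_-$ in $L^1$ as $t\to-\infty$, and
\begin{equation}\label{decay}
\|D^2\phi(t)\|_{L^\infty}\le C(1+|t|)^{-p}\quad\text{for some }p>3.
\end{equation}
As $t\to+\infty$, $f(t)$ does not converge in $L^1$ to any homogeneous state.
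It converges weakly to a homogeneous state $\bar g(v)$, and
\[
\|\bar g\|_{L^2}<\|F_-\|_{L^2},\qquad
-\int\bar g\log\bar g\,dv>-\int F_-\log F_-\,dv.
\]
\end{theorem}

The trajectories of \cite{MV} show that strong convergence cannot be replaced
by weak convergence in these statements. Our proof uses \eqref{nondeg} at
arbitrarily large velocities, so it does not cover compactly supported
equilibria. We make no attempt to estimate $\epsilon$.

Since the solution is far from equilibrium between the two times, perturbation
theory is not available there. There are two difficulties.

(i) The information at the times $0$ and $T$ must be turned into information
on $[0,T]$. We regard $f(0)$ and $f(T)$ as Hamiltonians on $\T^d\times\R^d$.
They are nearly integrable, and they are conjugate under the flow of the
characteristics. Hence this flow maps most KAM tori of $f(0)$ onto KAM tori of
$f(T)$. Characteristics which lead from one nearly flat Lagrangian graph to
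another almost minimize the action, with an error independent of $T$. KAM tori
of a transported quantity were used as dynamical invariants for the
three-dimensional Euler equations in \cite{KKP}. The link between Lagrangian
graphs and minimizing orbits is classical; see \cite{AV,Ch} for the related
multidimensional Birkhoff theorems.

(ii) We must show that a potential with so many almost minimizing orbits is
small. This is a stable version of the rigidity theorem of Hopf \cite{Ho},
which was extended to Newton equations by Bialy and Polterovich \cite{BP}, see
also \cite{Bi1,Bi2}. Those proofs integrate a Riccati equation over phase
space. They concern exactly minimizing orbits, and use second derivatives of
the potential together with periodicity or a growth condition in time. The
conservation laws of \eqref{VP} give us only a modulus of continuity for
$\phi$. We therefore work with the action itself. As in \cite{Bi2}, we use a
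velocity cutoff which is stretched towards infinity. In a ball of velocities
of radius $R$, the particles which resonate with a given Fourier mode of $\phi$
produce a gain of order $R^{d-1}$ in the action, while the cutoff costs only
$R^{d-2}$. The device of detecting an excursion in an exterior region, where
the estimates do not depend on the dynamics in the core, is used for wave
equations in \cite{JLSX}. Here the exterior region is that of large velocities.

Section~\ref{s2} constructs the almost minimizing characteristics.
Section~\ref{s3} contains the action inequality and the rigidity theorem, and
does not use the Poisson equation. The results stated above are proved in
Section~\ref{s4}.

\section{Construction of almost minimizing characteristics}\label{s2}

Points of $\T^d\times\R^d$ are written $z=(x,v)$. The ball of radius $R$ about
$c\in\R^d$ is $B_R(c)$, and $B_R=B_R(0)$. For a set $E$, $|E|$ is its outer
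Lebesgue measure, and $\osc u=\sup u-\inf u$. We write $a\lesssim b$ for
$a\le Cb$.

The conservation laws enter through the following standard bounds.

\begin{lemma}\label{apriori}
Let $d\le3$, and let $f$ be a solution on an interval containing $0$ with
$\|f(0)\|_{L^\infty}+\iint(1+|v|^2)f(0)\,dx\,dv\le M$. Then for all $t$
\[
\iint(1+|v|^2)f(t)\,dx\,dv+\|\phi(t)\|_{C^{1/5}}
+\int\rho(t)|\nabla\phi(t)|\,dx\le C(M),
\]
and $\phi$ has a modulus of continuity in $(t,x)$ which depends only on $M$.
\end{lemma}

\begin{proof}
Let $m_2=\iint|v|^2f$ and $q=(d+2)/d$. Splitting the velocity integral gives
$\|\rho\|_{L^q}\lesssim m_2^{1/q}$, and so
$\|\phi\|_{W^{2,q}}\lesssim m_2^{1/q}$. For $d\le3$ we have
$W^{2,q}\subset C^{1/5}$ and $W^{1,q}\subset L^{q'}$. In particular
$\|\nabla\phi\|_{L^2}^2=\iota\int\phi\rho\lesssim m_2^{1/q}$. As $q>1$, energy
conservation bounds $m_2$ for either sign, and the stated estimate follows. By
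the continuity equation $\partial_t\rho+\nabla\cdot\int vf\,dv=0$, the Fourier
coefficients of $\phi$ are Lipschitz in $t$, with constants depending only on
$M$. Together with the H\"older bound in $x$ this gives the modulus of
continuity.
\end{proof}

By a \emph{potential} on $[0,T]$ we mean a function
$\phi\in C([0,T];C^2(\T^d))$ with zero mean in $x$. The potential of a solution
of \eqref{VP} is of this type. The characteristics $(X,V)(t,z)$ are defined by
\[
\dot X=V,\qquad\dot V=-\nabla\phi(t,X),\qquad(X,V)(0,z)=z.
\]
For each $t$ the map $z\mapsto(X,V)(t,z)$ is a symplectic $C^1$ diffeomorphism,
and so preserves measure. We denote it by $\Phi$ when $t=T$. For $c\in\R^d$ and
a path $\sigma\in H^1([0,T];\T^d)$, put
\[
A_c(\sigma)=\int_0^T\Big[\frac12|\dot\sigma-c|^2-\phi(t,\sigma)\Big]dt.
\]
For $\eta>0$, let $\G(\phi,\eta)$ be the set of $z=(x,v)$ for which there is
$c\in\R^d$ with
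\begin{equation}\label{almost}
|c-v|\le\eta,\qquad A_c(X(\cdot,z))\le A_c(\sigma)+\eta
\quad\text{for every path }\sigma.
\end{equation}
No condition is imposed on the end points of $\sigma$. The pairs $(z,c)$ which
satisfy \eqref{almost} form a closed set. Hence $\G(\phi,\eta)$ is closed, and
the lexicographically smallest choice $c=c(z)$ is a Borel function on it.

We say that a sequence of potentials $\phi_n$ on $[0,T_n]$ is
\emph{asymptotically minimal} if
\[
\big|(\T^d\times B_R)\setminus\G(\phi_n,\eta)\big|\to0
\quad\text{for all }R,\eta>0.
\]
By a diagonal argument there are then $\eta_n\to0$ such that the sets
$\G_n=\G(\phi_n,\eta_n)$ satisfy
\begin{equation}\label{fill}
\big|(\T^d\times B_R)\setminus\G_n\big|\to0\quad\text{for all }R>0.
\end{equation}

An \emph{$\eta$-flat graph} is a set $\{v=c+\nabla\omega(x)\}$ with
$\omega\in C^2(\T^d)$ and $\|\nabla\omega\|_{L^\infty}\le\eta$. The graph of a
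$C^1$ map $u:\T^d\to\R^d$ is $\eta$-flat if it is Lagrangian and the range of
$u$ has diameter at most $\eta$; take $c=\int u\,dx$.

\begin{lemma}\label{graphs}
Let $c\in\R^d$ and $\omega\in C^2(\T^d)$. Let $\gamma_y(t)=X(t,y,c+\nabla
\omega(y))$, and set $Y(y)=\gamma_y(T)$ and $S(y)=\omega(y)+A_c(\gamma_y)$.
Then
\begin{equation}\label{dS}
dS=(\dot\gamma_y(T)-c)\cdot dY,
\end{equation}
and for every $y$ and every path $\sigma$,
\begin{equation}\label{compare}
A_c(\gamma_y)\le A_c(\sigma)+\osc S+\osc\omega.
\end{equation}
If $\Phi$ maps an $\eta$-flat graph $\Gamma$ into an $\eta$-flat graph, then
$\Gamma\subset\G(\phi,2\sqrt d\,\eta)$.
\end{lemma}

\begin{proof}
Formula \eqref{dS} is the first variation of the action; the boundary term at
$t=0$ cancels $d\omega$. The functional $\omega(\sigma(0))+A_c(\sigma)$ has a
minimizer among all paths. The minimizer solves
$\ddot\sigma=-\nabla\phi(t,\sigma)$ with the natural boundary condition
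$\dot\sigma(0)=c+\nabla\omega(\sigma(0))$, so it is one of the $\gamma_y$.
Therefore $A_c(\sigma)\ge\min S-\max\omega$ for every $\sigma$. Since
$A_c(\gamma_y)\le\max S-\min\omega$, we get \eqref{compare}.

Suppose that $\Phi$ maps $\{v=c+\nabla\omega\}$ into
$\{v=c'+\nabla\omega'\}$. Lift $Y$ to $\R^d$, where it is the identity plus a
periodic map. By \eqref{dS}, the function $S-\omega'\circ Y-(c'-c)\cdot Y$ is
constant. As $S$ is periodic, $c'=c$ and $\osc S\le\osc\omega'$. If both graphs
are $\eta$-flat, then $\osc\omega$ and $\osc\omega'$ are at most
$\sqrt d\,\eta$, and \eqref{compare} gives the last assertion.
\end{proof}

We use the KAM theorem in the following qualitative form. It is contained in
\cite[Theorem A]{Bo}, and goes back to \cite{Po} for an analytic integrable
part; see also \cite{Ko}. The flow of a Hamiltonian $H$ is that of the vector
field $(\nabla_vH,-\nabla_xH)$.

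\begin{theorem}\label{kam}
Let $d\ge2$, let $B\subset\R^d$ be a ball, and let $F$ be a smooth function
such that $\nabla F$ is a diffeomorphism of a neighborhood of $\overline B$
onto its image. For every $\eta>0$ there is $\epsilon>0$ such that, if
$\|H-F\|_{C^{2d+1}(\T^d\times B)}<\epsilon$, then $\T^d\times B$ is covered, up
to a set of measure $\eta$, by $\eta$-flat graphs which are invariant under the
flow of $H$. On each of them the flow is conjugate to a linear flow with
Diophantine frequency.
\end{theorem}

We can now state the main result of this section.

\begin{theorem}\label{construct}
Fix $F_\pm$ and $M$. Let $f_n$ be solutions on $[0,T_n]$ which satisfy the
hypotheses of Theorem~\ref{main}, or those of Theorem~\ref{oned}, with
$\epsilon=\epsilon_n\to0$. Then their potentials $\phi_n$ form an
asymptotically minimal sequence.
\end{theorem}

\begin{proof}
Fix $\eta>0$. Steps 1 and 2 treat the hypotheses of Theorem~\ref{main}, and
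Step 3 treats those of Theorem~\ref{oned}.

\step{1}{invariant tori at the two ends}
Put $H_n^-=f_n(0)$ and $H_n^+=f_n(T_n)$. By \eqref{hyp1}, \eqref{hyp2} and the
Arzel\`a--Ascoli theorem, $H_n^\pm\to F_\pm$ in $C^{2d+1}_{\rm loc}$. Let
$\K_n^\pm$ be the union of all $\eta$-flat graphs which are invariant under the
flow of $H_n^\pm$, and in which every orbit of this flow is dense. We claim
that
\begin{equation}\label{Kfill}
\big|(\T^d\times B_R)\setminus\K_n^\pm\big|\to0\quad\text{for all }R>0.
\end{equation}
If $d\ge2$, then by \eqref{nondeg} we can cover $B_R$, up to arbitrarily small
measure, by finitely many balls to which Theorem~\ref{kam} applies. This gives
\eqref{Kfill}. If $d=1$, we use compact intervals $I$ on which $F_\pm'\ne0$.
For large $n$ the level curves of $H_n^\pm$ through the points of $\T\times I$
are $\eta$-flat graphs, by the implicit function theorem. Each of them is a
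single periodic orbit, and \eqref{Kfill} follows again.

\step{2}{transport of the tori}
The Vlasov equation gives $H_n^+\circ\Phi_n=H_n^-$. Since $\Phi_n$ is
symplectic, it conjugates the flows of $H_n^-$ and $H_n^+$. Suppose that
$z\in\K_n^-$ and $\Phi_n(z)\in\K_n^+$. The graphs through $z$ and $\Phi_n(z)$
are the closures of the orbits of these points, so $\Phi_n$ maps the first onto
the second. By Lemma~\ref{graphs},
\begin{equation}\label{incl}
\K_n^-\cap\Phi_n^{-1}(\K_n^+)\subset\G(\phi_n,2\sqrt d\,\eta).
\end{equation}

Let $a>0$. For large $n$ we have $H_n^->a$ on the set
$\{|v|\le R,\ F_-(v)>2a\}$, so $\Phi_n$ maps this set into $\{H_n^+>a\}$. By
Lemma~\ref{apriori}, the part of $\{H_n^+>a\}$ where $|v|\ge R'$ has measure at
most $C/(aR'^2)$. Since $\Phi_n$ preserves measure, \eqref{Kfill} and
\eqref{incl} yield
\[
\limsup_{n\to\infty}\big|(\T^d\times B_R)\setminus\G(\phi_n,2\sqrt d\,\eta)\big|
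\le\big|\{v\in B_R:F_-(v)\le2a\}\big|+\frac{C}{aR'^2}.
\]
Let $R'\to\infty$ and then $a\to0$. As $F_->0$ almost everywhere, the
right-hand side tends to zero.

\step{3}{return with bounded variation}
Now $d=1$. Let $I$ be a compact interval on which $F_->0$ and $F_-'\ne0$, and
such that $F_-(I)$ contains no critical value of $F_+$. The positive critical
values of $F_+$ form a null set, which is closed in $(0,\infty)$ because $F_+$
tends to zero at infinity. Hence the interiors of such intervals cover almost
all of $\R$, and it suffices to show that
$|(\T\times I)\setminus\G(\phi_n,\eta)|\to0$.

For large $n$ the implicit function theorem gives $u_n$ with
\[
f_n(0,x,u_n(x,b))=F_-(b),\qquad u_n(x,b)-b\to0\ \text{ in }C^1(\T\times I).
\]
The graphs $\Gamma_b$ of $u_n(\cdot,b)$ are $o(1)$-flat, uniformly in $b\in I$.
The image $\Phi_n(\Gamma_b)$ is a simple closed curve in the level set
$\{f_n(T_n)=F_-(b)\}$. If $\ell_n(b)$ is its length, the coarea formula gives
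\[
\int_I\ell_n(b)|F_-'(b)|\,db\le M.
\]
So $\ell_n(b)\le\epsilon_n^{-1/4}$ outside a set of $b$ of measure
$O(\epsilon_n^{1/4})$.

Fix $b$ with this property, and write $\ell=\ell_n(b)$. The curve
$\Phi_n(\Gamma_b)$ is connected and lies in
$\{|F_+(v)-F_-(b)|\le\epsilon_n\}$. The preimage under $F_+$ of a small closed
neighborhood of $F_-(I)$ is compact, and $F_+'\ne0$ there. Hence there is a
constant $b'$ such that $v=b'+O(\epsilon_n)$ along the curve. Apply
Lemma~\ref{graphs} to $\Gamma_b=\{v=c+\partial_x\omega\}$. Over one period we
have $\int dS=0$, $\int dY=1$ and $\int|dY|\le\ell$. Thus \eqref{dS} gives first
$|b'-c|\lesssim\epsilon_n\ell$, and then
\[
\osc S\lesssim\epsilon_n(1+\ell)\ell\lesssim\epsilon_n^{1/2}.
\]
By \eqref{compare}, $\Gamma_b\subset\G(\phi_n,\eta)$ for large $n$, uniformly
in these $b$. The map $(x,b)\mapsto(x,u_n(x,b))$ tends to the identity in
$C^1$, so these graphs cover $\T\times I$ up to measure $o(1)$.
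\end{proof}

\section{Action inequality at large velocities}\label{s3}

In this section $d\ge1$ is arbitrary. We first derive an inequality along a
single almost minimizing characteristic, and control its error term at suitable
large velocities. Next we show that a Fourier mode of the potential gives a
definite contribution at all velocities which resonate with it. Integration
over a large ball of velocities then yields the rigidity theorem.

Fix $M,T_0>0$ and a modulus of continuity $\varpi$. All potentials in this
section satisfy
\begin{equation}\label{class}
T\ge T_0,\qquad|\phi|\le M,\qquad
|\phi(t,x)-\phi(t',x')|\le\varpi(|t-t'|+|x-x'|).
\end{equation}
No uniform bound on their derivatives is assumed. Define
\[
w_c(t,x)=\min_{\sigma(t)=x}\int_0^t\Big[\frac12|\dot\sigma-c|^2
-\phi(s,\sigma)\Big]ds,\qquad e_c(t)=\|\nabla w_c(t)\|_{L^2(\T^d)}^2,
\]
where the starting point $\sigma(0)$ is free. The function $w_c$ is continuous
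in $(c,t,x)$ and Lipschitz in $(t,x)$, and
\begin{equation}\label{HJ}
\partial_tw_c+c\cdot\nabla w_c+\frac12|\nabla w_c|^2+\phi=0
\quad\text{a.e.},\qquad w_c(0,\cdot)=0.
\end{equation}
These facts are standard.\footnote{The Lipschitz bound in $x$ follows by
translating paths. The bound in $t$ follows by extending or shortening
minimizers, whose velocities are bounded since $\dot\sigma(0)=c$. These bounds
depend on $\phi$ and $T$ and are not used quantitatively. At a point of
differentiability, $\partial_tw_c+\xi\cdot\nabla w_c\le\frac12|\xi-c|^2-\phi$
for every $\xi\in\R^d$, with equality for the final velocity of a minimizer.
This is \eqref{HJ}.}

\begin{lemma}\label{single}
Let $z$ and $c$ satisfy \eqref{almost}, and suppose that for some $\kappa>0$
\begin{equation}\label{osc}
\osc w_c(t,\cdot)\le\kappa+\sqrt{e_c(t)}\quad\text{for all }t\in[0,T].
\end{equation}
Let $\theta:[0,T]\to[0,1]$ be Lipschitz with $\int\theta|\theta'|\,dt\le1$.
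Then along the characteristic of $z$,
\begin{equation}\label{action}
\int_0^T\theta^2\Big[\frac12|V-c|^2+\frac14e_c-\phi(t,X)\Big]dt
\le3\eta+2\kappa+4\int_0^T(\theta')^2\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Let $a(t)=\int_0^t[\frac12|V-c|^2-\phi(s,X)]\,ds$ and
\[
\V(t)=a(t)-\int_{\T^d}w_c(t,x)\,dx.
\]
Integrating \eqref{HJ} in $x$, and recalling that $\phi$ has zero mean, we find
\[
\V'=\frac12|V-c|^2+\frac12e_c-\phi(t,X),\qquad\V(0)=0.
\]
By \eqref{almost} we have $a(T)\le\min w_c(T,\cdot)+\eta$, so $\V(T)\le\eta$.
The function $a(t)-w_c(t,X(t))$ is nondecreasing, by the definition of $w_c$.
It vanishes at $t=0$ and is at most $\eta$ at $t=T$. Hence \eqref{osc} gives
$|\V|\le\eta+\kappa+\sqrt{e_c}$, and
\begin{align*}
\int_0^T\theta^2\V'\,dt&=\theta(T)^2\V(T)-2\int_0^T\theta\theta'\V\,dt\\
&\le3\eta+2\kappa+2\int_0^T\theta|\theta'|\sqrt{e_c}\,dt.
\end{align*}
Finally, $2\theta|\theta'|\sqrt{e_c}\le\frac14\theta^2e_c+4(\theta')^2$.
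\end{proof}

If $d=1$, then \eqref{osc} holds for every $c$, by the Cauchy--Schwarz
inequality. In higher dimensions we give the particles a large velocity
orthogonal to a lattice vector $k$. They then feel only the Fourier modes
parallel to $k$, and $w_c$ is almost a function of one variable.

\begin{lemma}\label{transverse}
Let $k\in\Z^d\setminus\{0\}$ and $R,\kappa>0$. There is $c_0\in\R^d$ with
$k\cdot c_0=0$, depending only on $k,R,\kappa,M,\varpi$, such that \eqref{osc}
holds for all $c\in B_R(c_0)$.
\end{lemma}

\begin{proof}
For $d=1$ take $c_0=0$. Let $d\ge2$ and $P=k^\perp$. The set $P\cap\Z^d$ is a
lattice in $P$, so every point of $P$ is within some distance $r=r(k)$ of it.
Let $\Pi$ be the average over translations by the torus $P/(P\cap\Z^d)$. This
is the projection onto the Fourier modes in $\Z^d\cap\R k=\Z k_0$. Thus
$\Pi w_c(t,\cdot)$ is a $1$-periodic function of $k_0\cdot x$, and
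\[
\osc\Pi w_c(t,\cdot)\le\|\nabla\Pi w_c(t)\|_{L^2}\le\sqrt{e_c(t)}.
\]
It is therefore enough to prove that
\begin{equation}\label{shift}
w_c(t,x+y)\le w_c(t,x)+\kappa/2\quad\text{for all }x\in\T^d,\ y\in P,
\end{equation}
because this implies $|w_c-\Pi w_c|\le\kappa/2$. Fix $s\ge1$ with
$r^2/(2s)\le\kappa/4$, and put $\Lambda=4Ms+d+r^2$.

\step{1}{averaging}
We choose $c_0\in P$ so that
\begin{equation}\label{average}
\Big|\int_J(\phi-\Pi\phi)(t,\sigma(t))\,dt\Big|\le\frac\kappa8
\end{equation}
whenever $c\in B_R(c_0)$, $J\subset[0,T]$ is an interval with $|J|\le s$, and
$\int_J|\dot\sigma-c|^2\,dt\le\Lambda$.

Extend $\phi$ outside $[0,T]$ by its values at the end points, mollify in $t$,
and take a Fej\'er mean in $x$. This approximates $\phi-\Pi\phi$, uniformly
within $\kappa/(16s)$, by a sum
\[
\sum_{m\in\Xi}a_m(t)e^{2\pi im\cdot x},\qquad|a_m|+|a_m'|\le C.
\]
By \eqref{class}, the finite set $\Xi\subset\Z^d\setminus\R k$ and the constant
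$C$ can be chosen independently of $\phi$ and $T$. Write
\[
a_m(t)e^{2\pi im\cdot\sigma(t)}
=\big[a_m(t)e^{2\pi im\cdot(\sigma(t)-tc)}\big]e^{2\pi it\,m\cdot c}.
\]
The bracket is bounded, and its total variation on $J$ is at most
$C(s+2\pi|m|\sqrt{s\Lambda})$. An integration by parts bounds the integral of
this term over $J$ by $C'/|m\cdot c|$. No $m\in\Xi$ is orthogonal to $P$, so
there is $\nu\in P$ with $m\cdot\nu\ne0$ for all $m\in\Xi$. Then
\eqref{average} holds for $c_0=N\nu$ with $N$ large.

\step{2}{comparison of paths}
Let $\sigma$ be a minimizer for $w_c(t,x)$, and let $J=[\max(0,t-s),t]$. We
have
\begin{equation}\label{kinetic}
\int_J|\dot\sigma-c|^2\le4Ms+d.
\end{equation}
If $t\le s$, this follows by comparison with the line of velocity $c$ ending at
$x$. If $t>s$, compare on $J$ with a line which has the same end points in
$\T^d$ and whose velocity is within $\sqrt d/(2s)$ of $c$.

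We construct a path $\tilde\sigma$ ending at $x+y$. If $t\le s$, let
$\tilde\sigma=\sigma+y$. If $t>s$, let $\tilde\sigma=\sigma$ on $[0,t-s]$. On
$J$, keep the component of the velocity along $k$, and replace the component in
$P$ by the constant $c_P+\xi/s$. Here $c_P$ is the orthogonal projection of $c$
to $P$, and $\xi\in P$ with $|\xi|\le r$ is chosen so that
$\tilde\sigma(t)=x+y$ in $\T^d$. In both cases
\[
\int_J|\dot{\tilde\sigma}-c|^2\le\int_J|\dot\sigma-c|^2+\frac{r^2}s\le\Lambda,
\]
and $\Pi\phi$ takes the same values along $\sigma$ and $\tilde\sigma$. Apply
\eqref{average} to both paths. The action of $\tilde\sigma$ exceeds that of
$\sigma$ by at most $r^2/(2s)+\kappa/4\le\kappa/2$, which proves \eqref{shift}.
\end{proof}

The next lemma bounds $e_c$ from below on a slab of velocities. The bound does
not deteriorate when $c$ is large.

\begin{lemma}\label{resonance}
For every $\delta>0$ there are $K,\beta>0$ and
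$0<\lambda\le\min(1,T_0)$, depending only on $\delta,M,T_0,\varpi$, with the
following property. Let $J\subset[0,T]$ be an interval with
$\lambda/2\le|J|\le\lambda$ and $\max_{J\times\T^d}|\phi|\ge\delta$. Then there
is $k\in\Z^d$ with $0<|k|\le K$ such that
\[
\int_Je_c(t)\,dt\ge\beta\quad\text{whenever }|k\cdot c|\le|k|.
\]
\end{lemma}

\begin{proof}
The Fej\'er means of $\phi(t)$ converge uniformly, at a rate which depends only
on $M$ and $\varpi$. Hence there are $K,b>0$ such that
$\|\phi(t)\|_{L^\infty}\ge\delta$ implies $|\hat\phi(t,k)|\ge b$ for some $k$
with $0<|k|\le K$. Choose $\lambda$ with $\varpi(\lambda)\le b/2$. Let
$\zeta\ge0$ be a smooth function supported in the interior of $J$, with
$\int\zeta=1$ and $|\zeta|+|\zeta'|\le C(\lambda)$. For a suitable $k$ we then
have $|\int\zeta(t)\hat\phi(t,k)\,dt|\ge b/2$.

Test \eqref{HJ} against $\zeta(t)e^{-2\pi ik\cdot x}$. We have
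$2\pi|k||\hat w_c(t,k)|\le\sqrt{e_c(t)}$ and $|k\cdot c|\le|k|$, so
\[
\frac b2\le C(\lambda)\int_J\big(\sqrt{e_c}+e_c\big)\,dt
\le C(\lambda)\Big[\Big(\int_Je_c\,dt\Big)^{1/2}+\int_Je_c\,dt\Big].
\]
This gives the lower bound.
\end{proof}

\begin{theorem}\label{rigidity}
Let $\phi_n$ be an asymptotically minimal sequence of potentials on $[0,T_n]$
which satisfy \eqref{class}. Then $\sup_{[0,T_n]\times\T^d}|\phi_n|\to0$.
\end{theorem}

\begin{proof}
Take $\eta_n\to0$ and $\G_n$ as in \eqref{fill}, and let $c=c_n(z)$ be the
Borel function on $\G_n$ given by \eqref{almost}. We suppress the index $n$ in
$X$, $V$, $c$ and $e_c$.

\step{1}{integration over a ball of velocities}
Fix $k\in\Z^d\setminus\{0\}$, $R\ge4$, $\tau\ge1$ and $\kappa>0$, and let $c_0$
be given by Lemma~\ref{transverse}. For $t_0\in[0,T_n]$ set
\[
h(v)=\Big(1-\frac{|v-c_0|}R\Big)_+,\qquad
\theta(t)=\Big(1-\frac{|t-t_0|}{4\tau}\Big)_+.
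\]
Then $\int\theta|\theta'|\le1$ and $\int(\theta')^2\le1/(2\tau)$. In this step
and the next, implicit constants depend only on $d$, and $o(1)$ denotes a
quantity which tends to zero as $n\to\infty$, uniformly in $t$ and $t_0$. The
set $\G_n'=\{z\in\G_n:c(z)\in B_R(c_0)\}$ has measure $|\G_n'|\lesssim R^d$ for
large $n$.

Fix $t$, and consider the two functions
\[
g_1(z)=h(c(z))^2\,\mathbf 1_{\G_n}(z),\qquad g_2(z)=h(V(t,z))^2.
\]
The flow preserves measure and $\phi_n$ has zero mean, so
\[
\int g_2\,dz=\int h^2\,dv,\qquad\int g_2\,\phi_n(t,X)\,dz=0.
\]
By \eqref{fill} and $|c-v|\le\eta_n$, we also have
$\int g_1\,dz=\int h^2\,dv+o(1)$. Consequently
\[
\int|g_1-g_2|\,dz=2\int(g_1-g_2)_+\,dz+o(1)
\le\frac4R\int_{\G_n'}h(c)|V-c|\,dz+o(1).
\]
Note that no information on the characteristics outside $\G_n$ was needed. It
follows that
\begin{multline*}
\Big|\int_{\G_n'}h(c)^2\phi_n(t,X)\,dz\Big|
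\le\|\phi_n(t)\|_{L^\infty}\int|g_1-g_2|\,dz\\
\le\frac14\int_{\G_n'}h(c)^2|V-c|^2\,dz
+\frac{16|\G_n'|}{R^2}\|\phi_n(t)\|_{L^\infty}^2+o(1).
\end{multline*}
Lemma~\ref{single} applies to every $z\in\G_n'$. Multiply \eqref{action} by
$h(c)^2$ and integrate over $\G_n'$. The first term on the right of the last
display is absorbed, and we obtain
\begin{equation}\label{upper}
\int_{\G_n'}h(c)^2\int_0^{T_n}\theta^2e_c\,dt\,dz
\lesssim R^{d-2}\int_0^{T_n}\theta^2\|\phi_n\|_{L^\infty}^2\,dt
+\frac{R^d}\tau+R^d\kappa+o(1).
\end{equation}

\step{2}{counting the intervals on which the potential is large}
Given $\delta>0$, take $K,\beta,\lambda$ from Lemma~\ref{resonance}. Divide
$[0,T_n]$ into intervals with lengths in $[\lambda/2,\lambda]$. Call such an
interval $J$ \emph{$\delta$-active} if $\max_{J\times\T^d}|\phi_n|\ge\delta$,
and assign to each active interval a vector $k$ as in that lemma. Let
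$N_{\delta,n}(t_0,\tau)$ be the number of $\delta$-active intervals which meet
$[t_0-\tau,t_0+\tau]$. On these intervals $\theta\ge1/2$.

Since $k\cdot c_0=0$, it follows from \eqref{fill} that for large $n$
\[
\big|\{z\in\G_n:\ |c-c_0|\le R/2,\ |k\cdot c|\le|k|\}\big|\gtrsim R^{d-1}.
\]
On this set $h(c)\ge1/2$. By Lemma~\ref{resonance}, each of the counted
intervals with assigned vector $k$ contributes at least a constant times
$\beta R^{d-1}$ to the left side of \eqref{upper}. Summing over $0<|k|\le K$,
we get
\begin{equation}\label{count}
N_{\delta,n}(t_0,\tau)\le C_\delta\Big[\frac1R\int_0^{T_n}\theta^2
\|\phi_n\|_{L^\infty}^2\,dt+\frac R\tau+R\kappa\Big]+o(1),
\end{equation}
where $C_\delta$ does not depend on $R$, $\tau$, $\kappa$ or $t_0$.

\step{3}{choice of the parameters}
Define
\[
N_\delta(\tau)=\limsup_{n\to\infty}\ \sup_{t_0\in[0,T_n]}
N_{\delta,n}(t_0,\tau).
\]
This is an integer. In \eqref{count} we let $n\to\infty$ and then
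$\kappa\to0$. The integral is at most $8\tau M^2$, so the choice $R=\tau$ gives
\begin{equation}\label{first}
N_\delta(\tau)\le C_\delta(8M^2+1)\quad\text{for all }\delta>0,\ \tau\ge4.
\end{equation}
This bound is independent of $\tau$, and we use it to improve the estimate of
the integral. For any $\delta_1>0$, separating the $\delta_1$-active intervals
gives
\[
\int_0^{T_n}\theta^2\|\phi_n\|_{L^\infty}^2\,dt
\le8\tau\delta_1^2+M^2N_{\delta_1,n}(t_0,4\tau).
\]
Now take $R=\delta_1\tau$ in \eqref{count}, with $\tau\ge\max(1,4/\delta_1)$.
Using \eqref{first} for $\delta_1$, we find
\[
N_\delta(\tau)\le C_\delta\Big[9\delta_1
+\frac{M^2C_{\delta_1}(8M^2+1)}{\delta_1\tau}\Big].
\]
Choose $\delta_1=1/(20C_\delta)$ and then $\tau$ large. The right side is less
than $1$, so $N_\delta(\tau)=0$. Thus for large $n$ there is no $\delta$-active
interval, that is, $\sup|\phi_n|<\delta$.
\end{proof}

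\section{No return to homogeneous equilibria}\label{s4}

Before completing the proofs, we describe the mechanism in terms of particles.
In a homogeneous state the particles of a given velocity form a flat sheet in
phase space. Suppose that an instability produces a field of definite size,
even for a short time. By Section~\ref{s3}, a definite amount of particles then
fails to minimize the action, by a definite margin. No later field can remove
this defect, since the defect of a trajectory can only increase with time. By
Section~\ref{s2}, these particles cannot be reassembled into nearly flat
sheets. An admissible equilibrium distinguishes the sheets from one another, so
the damage remains visible in the distribution function.

It remains to pass from the potential to the distribution function.

\begin{lemma}\label{close}
Let $d\le3$ and let $F$ be admissible. Let $f_n$ be solutions on $[0,T_n]$
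which satisfy the hypothesis of Lemma~\ref{apriori} with a fixed $M$, and let
$f_n(0)\to F$ in $L^1$. If the sequence $\phi_n$ is asymptotically minimal and
$\delta_n:=\sup|\phi_n|\to0$, then
\[
\sup_{0\le t\le T_n}\big(\|f_n(t)-F\|_{L^1}+\|\nabla\phi_n(t)\|_{L^2}\big)\to0.
\]
\end{lemma}

\begin{proof}
The field is controlled by
$\|\nabla\phi_n\|_{L^2}^2=\iota\int\phi_n\rho_n\le M\delta_n$.

Take $\eta_n$ and $\G_n$ as in \eqref{fill}. Let $z\in\G_n$ and $s\ge1$, and
let $J\subset[0,T_n]$ be an interval with $|J|\le1$. If $T_n\le s$, we compare
the characteristic with a line of velocity $c$ on all of $[0,T_n]$. Otherwise
we enlarge $J$ to an interval of length $s$, and compare there with a line as
in the proof of \eqref{kinetic}. In both cases \eqref{almost} gives
\[
\int_J|V-c|^2\,dt\le2\eta_n+4s\delta_n+\frac d{4s}.
\]
Since $s$ is arbitrary and $|c-v|\le\eta_n$, we conclude that
\begin{equation}\label{slow}
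\int_J|V(t,z)-v|\,dt\to0\quad\text{uniformly in }z\in\G_n\text{ and }J.
\end{equation}

Let $d\mu_n=f_n(0,z)\,dz$. The $\mu_n$-measure of the complement of $\G_n$
tends to zero. By Lemma~\ref{apriori},
\[
\int|V(t,z)-V(t',z)|\,d\mu_n
\le\Big|\int_{t'}^t\!\int\rho_n|\nabla\phi_n|\,dx\,ds\Big|\lesssim|t-t'|.
\]
Fix $0<\lambda\le1$. For $t\le\lambda$ we use this with $t'=0$. For $t>\lambda$
we combine it with \eqref{slow} and
\[
|V(t)-v|\le\frac1\lambda\int_{t-\lambda}^t
\big(|V(t)-V(t')|+|V(t')-v|\big)\,dt'.
\]
In either case $\int\min(1,|V(t)-v|)\,d\mu_n\lesssim\lambda+o(1)$. Since
$\lambda$ is arbitrary and $f_n(0)\to F$ in $L^1$,
\begin{equation}\label{measure}
\sup_{0\le t\le T_n}\int\min(1,|V(t,z)-v|)F(v)\,dz\to0.
\end{equation}

The flow preserves measure, so $F(v)$ and $F(V(t,z))$ have the same integral,
and
\begin{align*}
\|f_n(t)-F\|_{L^1}&=\int|f_n(0,z)-F(V(t,z))|\,dz\\
&\le\|f_n(0)-F\|_{L^1}+2\int\big(F(v)-F(V(t,z))\big)_+\,dz.
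\end{align*}
Given $a>0$, choose $r>0$ such that $|F(v)-F(v')|\le a^2$ when $|v-v'|\le r$.
Then
\[
\big(F(v)-F(V)\big)_+\le F(v)\big(\mathbf 1_{\{F(v)\le a\}}+a
+\mathbf 1_{\{|V-v|>r\}}\big).
\]
Integrate, use \eqref{measure}, and let $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{oned}]
Suppose that one of the theorems fails. Then there are solutions $f_n$ on
$[0,T_n]$ which satisfy its hypotheses with $\epsilon_n\to0$ and violate
\eqref{concl}. In both cases $f_n(0)$ is bounded in $L^\infty$ and converges to
$F_-$ in $L^1$; for Theorem~\ref{oned} this follows from uniform convergence
and the moment bound. By Lemma~\ref{apriori} the potentials $\phi_n$ are
uniformly bounded and have a common modulus of continuity. By
Theorem~\ref{construct} they form an asymptotically minimal sequence.

After passing to a subsequence, either $\inf T_n>0$ or $T_n\to0$. In the first
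case Theorem~\ref{rigidity} gives $\sup|\phi_n|\to0$. In the second case the
same holds by equicontinuity, because all Fourier coefficients of $\phi_n(0)$
tend to zero. Now Lemma~\ref{close} contradicts the choice of $f_n$. The last
assertion of Theorem~\ref{main} follows by taking
$\delta<\frac12\|F_+-F_-\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Lemma~\ref{apriori} the second moment of $f(t)$ is bounded on $\R$. If
$\|f(t_n)\|_{C^{2d+2}}$ were bounded along a subsequence, Theorem~\ref{main}
on the intervals $[-n,t_n]$ would give $f\equiv F_-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{entropy}]
We compare the behavior of the characteristics at the two ends of the time
axis.

\step{1}{the scattering map}
By \eqref{decay}, $\phi$ and $\nabla\phi$ are also $O((1+|t|)^{-p})$. The maps
\[
\Psi_t(z)=\big(X(t,z)-tV(t,z),\,V(t,z)\big)
\]
form the flow of the Hamiltonian $\phi(t,y+tv)$ in the variables $(y,v)$. Its
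vector field has $C^1$ norm $O((1+|t|)^{2-p})$, which is integrable in time.
Hence $\Psi_t$ and $\Psi_t^{-1}$ converge in $C^1$ as $t\to\pm\infty$, and the
limits $\Psi_\pm$ are symplectic $C^1$ diffeomorphisms. They change velocities
by a bounded amount. It follows that
\[
f(t,x+tv,v)=f(0)\circ\Psi_t^{-1}(x,v)\to g_\pm:=f(0)\circ\Psi_\pm^{-1}
\quad\text{in }L^1.
\]
By hypothesis $g_-=F_-$. With $\Sigma=\Psi_+\circ\Psi_-^{-1}$ we have
$g_+\circ\Sigma=F_-$.

\step{2}{the profile $g_+$ depends on $x$}
Suppose instead that $g_+=F_+(v)$; this function is of class $C^1$. The
symplectic map $\Sigma$ takes integral curves of $(\nabla F_-(v),0)$ to
integral curves of $(\nabla F_+(v),0)$. Hence the velocity component of
$\Sigma$ is constant on each line $s\mapsto(y+s\nabla F_-(b),b)$. By
\eqref{nondeg}, the components of $\nabla F_-(b)$ are rationally independent
for almost every $b$, and these lines are then dense in $\T^d\times\{b\}$. By
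continuity, $\Sigma$ maps every torus $\T^d\times\{b\}$ into a torus
$\T^d\times\{b'\}$.

The characteristic with $\Psi_-(z)=(y,b)$ satisfies
\[
X(t)=y+tb-\int_{-\infty}^t(t-s)\nabla\phi(s,X(s))\,ds.
\]
On $(-\infty,-n]$ this is a fixed point equation in the uniform norm, with
contraction constant $O(n^{2-p})$. Therefore
$\partial_yX(-n)=\mathrm{Id}+o(1)$ and $V(-n)=b+o(1)$ as $n\to\infty$,
uniformly in $(y,b)$. For fixed $b$, the points $(X,V)(-n)$ thus form a $C^1$
graph over $\T^d$. It is Lagrangian, being a symplectic image of
$\T^d\times\{b\}$, and so it is $o(1)$-flat. These graphs cover phase space.

In the same way, the characteristics with $\Psi_+(z)\in\T^d\times\{b'\}$ form
an $o(1)$-flat graph at time $n$. Hence the flow from time $-n$ to time $n$
maps each of the first graphs into one of the second. By Lemma~\ref{graphs},
the potentials $\phi(t-n,x)$ on $[0,2n]$ form an asymptotically minimal
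sequence. They satisfy \eqref{class}, because $\phi$ is continuous and tends to
zero uniformly as $|t|\to\infty$. Theorem~\ref{rigidity} gives $\phi\equiv0$.
Then $f(t,x+tv,v)$ does not depend on $t$, so $f\equiv F_-$, contrary to our
assumption.

\step{3}{the weak limit}
If $f(t)$ converged in $L^1$ to a homogeneous state as $t\to+\infty$, that
state would equal $g_+$, which Step 2 excludes. By the Riemann--Lebesgue lemma,
$f(t)$ converges weakly to $\bar g(v)=\int g_+(x,v)\,dx$. The functions $F_-$,
$g_+$ and $\bar g$ are bounded and have finite mass and second moment, so their
entropies are finite. Since $\Sigma$ preserves measure and $g_+$ depends on
$x$, the strict form of Jensen's inequality gives
\[
\int Q(\bar g)\,dv<\iint Q(g_+)\,dx\,dv=\int Q(F_-)\,dv
\]
for $Q(s)=s^2$ and for $Q(s)=s\log s$.
\end{proof}

\end{document}
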